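# A cuspidal plane curve with a non-Hopfian fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an irreducible complex plane algebraic curve, with nodes and ordinary cusps only, such that the fundamental group of its complement is isomorphic to a proper retract of itself. Thus, the group of a plane curve need not be Hopfian. In particular, Zariski's question on the residual finiteness of such groups has a negative answer.

## 1. Introduction

### 1.1. Principal results

This paper deals with the group $\pi_1(\mathbb P^2\smallsetminus C)$ of a reduced complex algebraic curve $C\subset\mathbb P^2$. Recall that a group is *Hopfian* if each of its surjective endomorphisms is injective. By Mal'cev [Ma], a finitely generated linear group is residually finite, and a finitely generated residually finite group is Hopfian. A curve is called *cuspidal* if its singular points are nodes and ordinary cusps.

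O. Zariski [Z2] asked whether the group of a plane curve is always residually finite. This is so in degree at most five, see S. Ye, K. Zhu [YZ]. For smooth projective varieties, the first counterexamples are due to D. Toledo [To]; see also W. Hu, P. Wu [HW]. They do not settle the case of curves: a generic projection presents a projective group merely as a quotient of a finite index subgroup of a curve group.

The result closest to ours concerns *Hurwitz curves*, which are a topological analogue of algebraic ones. O. V. Kulikova [Ku] found a reducible Hurwitz curve with a non-Hopfian group. Recently, A. Suciu [Su] made this example explicit and showed that its group is not that of any smooth quasi-projective variety; he lists Zariski's question as open. We prove that the Hopf property fails for algebraic curves as well, even in the most classical setting.

**Theorem 1.1.1.** *There is an irreducible cuspidal curve $C\subset\mathbb P^2$ whose group $\pi=\pi_1(\mathbb P^2\smallsetminus C)$ is isomorphic to a semidirect product $L\rtimes\pi$, where $L$ is a nontrivial nilpotent group of exponent $3$. In particular, $\pi$ is not Hopfian.*

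Consequently, $\pi$ is neither residually finite nor linear over any field. The proof is completed in Section 5.4.

### 1.2. Other results

Theorem 1.1.1 is deduced from two independent statements. A *good pair* $(X,X^\circ)$ consists of a normal projective variety $X$ of dimension at least $3$ and a smooth open subset $X^\circ$ whose complement has codimension at least $3$.

**Theorem 1.2.1.** *There is a good pair such that $\Gamma=\pi_1(X^\circ)$ splits as $H\rtimes Q$, where $H\subset[\Gamma,\Gamma]$ is nilpotent of exponent $3$ and has $Q$-equivariant endomorphisms $\varphi,\psi$ with $\varphi\psi=\mathrm{id}\ne\psi\varphi$.*

For a group $\Gamma$, denote by $W_n(\Gamma)$ the normal closure of a transposition in $\Gamma^n\rtimes\mathbb S_n$. For $n\ge3$, it consists of the elements $(g_1,\dots,g_n)\sigma$ with $g_1\cdots g_n\in[\Gamma,\Gamma]$.

**Theorem 1.2.2.** *For any good pair, there are an integer $n\ge3$ and an irreducible cuspidal curve whose group is a central extension of $W_n(\pi_1(X^\circ))$.*

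The source of $\varphi$ and $\psi$ is a ring $R$ containing elements with $yy'=1\ne y'y$. It is a quotient of a group ring attached to an auxiliary plane curve, and its defining relations are local. We impose them by killing powers of local braid monodromies. The group $H$ turns out to be a Heisenberg group over $R$, on which $y$ and $y'$ act by multiplication.

Several ingredients have earlier origins. Killing powers of vanishing cycles is an idea of F. Bogomolov and L. Katzarkov [BK]. Our braid representation is of Magnus–Long–Moody type, see [Bi], [Lo]. Non-Hopfian finitely presented groups built from triangular matrices go back to H. Abels [Ab]. Discriminants were used as a source of cuspidal curves by I. Dolgachev and A. Libgober [DL]. Finally, $W_n$ appears in C. Liedtke's work [Li] on generic projections, and Theorem 1.2.2 is in the spirit of the conjectures of [ADKY].

### 1.3. Contents of the paper

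The auxiliary curve and the ring $R$ are constructed in §2. In §3, we introduce a family of punctured lines, its monodromy over $R$, and the degenerations to be killed. The resulting group is studied in §4, where Theorem 1.2.1 is proved. The passage to cuspidal curves occupies §5.

Throughout, $\mathbb F$ is the field with three elements and $[g,h]=ghg^{-1}h^{-1}$.

## 2. The auxiliary curve

We find a cycle of curves on a ball quotient whose lift to the ball never closes up. Projecting it to the plane, we obtain a ring in which an idempotent is strictly smaller than an equivalent one.

### 2.1. A cycle of mirrors

Let $\mathcal O=\mathbb Z[e^{\pi i/4}]$, and let $\Lambda\subset GL_3(\mathcal O)$ be the unitary group of the form
$$h=|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2 .$$
The Galois conjugate form is definite. Hence $\Lambda$ acts properly and cocompactly on the complex hyperbolic plane $\mathbf H$ of negative lines.

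A *mirror* is a complex geodesic $v^\perp\subset\mathbf H$ with $v\in\mathcal O^3$ and $h(v,v)=1$. The mirrors form a locally finite family. If two distinct mirrors $v^\perp$, $v'^\perp$ meet, all conjugates of the algebraic integer $h(v,v')$ have absolute value less than $1$, so that $h(v,v')=0$. Thus, mirrors meet orthogonally, and at most two pass through a point.

Since the curvature of $\mathbf H$ is bounded above by a negative constant, there is $l_0>0$ such that no broken geodesic with right angles and segments of length at least $l_0$ is closed. Let $o\in\mathbf H$ be the line spanned by $e_3$. The stabilizer of $e_1$ in $\Lambda$ is a lattice in $U(1,1)$, and we pick an element $g$ in it with $l:=\operatorname{dist}(o,go)\ge l_0$. Let $t\in\Lambda$ be the transposition of $e_1,e_2$ followed by $g$, and put
$$v_i=t^ie_2,\qquad \Xi_i=v_i^\perp,\qquad o_i=t^io=\Xi_i\cap\Xi_{i+1}.$$
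Then $\operatorname{dist}(o_{i-1},o_i)=l$, and the vectors $v_0=e_2$, $v_1=e_1$, $v_2=ge_2$ are linearly independent.

Let $\Lambda'$ be the principal congruence subgroup of a large prime level $p$. We can assume that $\Lambda'$ acts freely, that its nontrivial elements move $o$ by at least $2l$, and that $v_0,v_1,v_2$ form a basis modulo $p$. Since $\Lambda'$ is normal, its nontrivial elements move each $o_i$ by at least $2l$. Let $r$ be the order of $t$ in $\Lambda/\mu_8\Lambda'$, where $\mu_8$ is the group of scalars in $\Lambda$.

Consider the oriented graph with vertices $\gamma\Xi_i$ and edges $\gamma\Xi_i\to\gamma\Xi_{i+1}$, where $\gamma\in\Lambda'$ and $i\in\mathbb Z$.

**Lemma 2.1.1.** *This graph has no oriented cycles.*

*Proof.* Suppose that $\gamma v_i=\lambda v_j$ with $\gamma\in\Lambda'$. Then $\lambda\in\mathcal O$ and $\lambda\bar\lambda=1$, so $\lambda\in\mu_8$. Modulo $p$, the matrix $\lambda t^{j-i}$ fixes $v_0$, hence also $v_1$ and $v_2$. Therefore $r$ divides $j-i$.

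It follows that an oriented path enters a translate of $\Xi_i$ at a point of $\Lambda'o_{i-1}$ and leaves it at a point of $\Lambda'o_i$. These orbits are at distance at least $l$. Joining the consecutive points by geodesics within the mirrors, we obtain a broken geodesic with right angles and segments of length at least $l_0$. It cannot be closed. ∎

### 2.2. The curve $D$

**Proposition 2.2.1.** *There are a reduced curve $D\subset\mathbb P^2$ with simple singularities, nodes $q_i\in D$, $i\in\mathbb Z/r$, with commuting local meridians $\nu_i,\nu_i'$, and a representation $V$ of $\pi_1(\mathbb P^2\smallsetminus D)$ over $\mathbb F$ such that:*

1. *$\nu_i'$ and $\nu_{i+1}$ are meridians of the same component of $D$;*
2. *the square of each meridian acts trivially on $V$;*
3. *on $V$, one has $(1-\nu_i)(1+\nu_i')=0$ for all $i$, and $\nu_0\ne\nu_0'$.*

*Proof.* The images of the mirrors $\Xi_i$ form a nodal curve $D'$ in the smooth projective surface $S=\Lambda'\backslash\mathbf H$. Take a generic projection $S\to\mathbb P^2$ given by a sufficiently ample line bundle. Let $D$ be the union of the branch curve and the image of $D'$, and let $q_i$ be the image of $o_i$.

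By the usual transversality count, the projection has only folds and cusps, and it immerses $D'$. The curve $D'$ crosses the ramification curve transversally, away from the cusps and from its own nodes. All further coincidences of images are transversal double points. Thus, $D$ has singularities of types $\mathbf A_1,\mathbf A_2,\mathbf A_3$ only, and each $q_i$ is a node of $D$ off the branch curve. Let $\nu_i,\nu_i'$ be the meridians of the branches coming from $\Xi_i,\Xi_{i+1}$, respectively. Then (1) holds.

Let $\Omega$ be the set of vertices reachable from $\Xi_1$ by oriented paths, including $\Xi_1$ itself. By Lemma 2.1.1, $\Xi_0\notin\Omega$. The linking number modulo $2$ with the union of the mirrors in $\Omega$ defines a rank one local system over $\mathbb F$, with monodromy $-1$ about these mirrors. Restrict it to the preimage of $\mathbb P^2\smallsetminus D$ in $\mathbf H$. This preimage is a covering of $\mathbb P^2\smallsetminus D$, and we let $V$ be the direct image with finite supports.

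A meridian of the image of $D'$ acts on $V$ diagonally, by signs. The square of a meridian of the branch curve lifts to closed loops not linked with the mirrors. This gives (2).

Near $q_i$, the meridians $\nu_i,\nu_i'$ act trivially on all sheets except those through the points $\gamma o_i$. On such a sheet, $\nu_i=-1$ if and only if $\gamma\Xi_i\in\Omega$, and $\nu_i'=-1$ if and only if $\gamma\Xi_{i+1}\in\Omega$. The former implies the latter, and the converse fails at $o_0$. This gives (3). ∎

### 2.3. The ring $R$

Let $f$ be a homogeneous equation of $D$ and $\hat D=\{f=0\}\subset\mathbb C^3$. Denote by $\kappa\in\pi_1(\mathbb C^3\smallsetminus\hat D)$ the central class of the scalar circle. Fix an integer $k\gg0$ and put
$$\Pi=\pi_1(\mathbb C^3\smallsetminus\hat D)/\langle\kappa^k\rangle .$$
This is a finite central extension of $\pi_1(\mathbb P^2\smallsetminus D)$. From now on, meridians are taken in $\mathbb C^3\smallsetminus\hat D$. Let $R$ be the quotient of $\mathbb F\Pi$ by the relations
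$$\mu^2=1\quad\text{for all meridians }\mu,\qquad (1-\nu_i)(1+\nu_i')=0\quad\text{for all }i .$$

**Lemma 2.3.1.** *There are $y,y'\in R$ with $yy'=1\ne y'y$.*

*Proof.* The commuting idempotents $p_i=\frac12(1-\nu_i)$ and $p_i'=\frac12(1-\nu_i')$ satisfy $p_ip_i'=p_i$, and $p_i'$ is conjugate to $p_{i+1}$. Hence
$$Rp_{i+1}\cong Rp_i\oplus R(p_i'-p_i).$$
Since $V$ is an $R$-module, $p_0'\ne p_0$. Going once around the cycle, we get $Rp_0\cong Rp_0\oplus J$ with $J\ne0$, and then $R\cong R\oplus J$. So the left module $R$ has a surjective endomorphism that is not injective. It is the right multiplication by an element $y'$ that has a left inverse $y$ but is not invertible. ∎

## 3. Polynomial curves and their braid monodromy

In this section, we pull $D$ back to a variable polynomial curve and add ten free punctures. We describe the monodromy of this family over $R$ and list several degenerations on which it is trivial.

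### 3.1. The space $T$

Fix $s_\infty\in\mathbb C^3$ with $f(s_\infty)=1$. Let $T$ be the affine space of polynomial maps $s\colon\mathbb C\to\mathbb C^3$ with leading term $s_\infty z^k$. Since $k\gg0$, jets of small order of $s$ at several points can be prescribed independently; all general position statements below follow from this.

The polynomial $f\circ s$ is monic of degree $m=k\deg f$. Its roots are called *black*. Let $T^\circ\subset T$ be the set where they are simple. The complement of $T^\circ$ consists of irreducible hypersurfaces of two kinds:

- for each component of $\hat D$, the closure of the set of maps tangent to it;
- for each $p\in\operatorname{Sing}D$, the set $T_p$ of maps meeting the line over $p$.

At a generic point of each hypersurface, $f\circ s$ has exactly one multiple root. A meridian of a hypersurface of the first kind is called a *tangency meridian*; its braid is a half twist.

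The group $\pi_1(T^\circ)$ acts on $F:=\pi_1(\mathbb P^1\smallsetminus\{\text{black roots}\},\infty)$. Since $s$ takes a large circle to $\kappa^k$, it induces an invariant homomorphism $\rho\colon F\to\Pi$.

**Lemma 3.1.1.** *The map $\rho$ identifies $\Pi$ with the quotient $F'$ of $F$ by the relations $\sigma(g)=g$, where $g\in F$ and $\sigma$ runs over all tangency meridians.*

*Proof.* The evaluation $(s,z)\mapsto s(z)$ makes $\{f(s(z))\ne0\}\subset T\times\mathbb C$ an affine bundle over $\mathbb C^3\smallsetminus\hat D$. By the Zariski–van Kampen theorem [vK], $\Pi$ is therefore the largest quotient of $F$ on which $\pi_1(T^\circ)$ acts trivially. The action on $F'$ factors through $\pi_1(T\smallsetminus\bigcup T_p)$. It remains to show that a meridian of $T_p$ acts trivially on $F'$.

Let $\xi,\eta$ be linear forms defining the line over $p$. Choose $s_0$ with $s_0(0)\neq0$ so that $\xi\circ s_0$ and $\eta\circ s_0$ have double zeros at $z=0$, and $s_0$ meets no singular line elsewhere. For $s$ near $s_0$, write the Weierstrass polynomial of $\xi\circ s$ as $(z-z_0)^2-\alpha$, and the remainder of $\eta\circ s$ modulo it as $\beta(z-z_0)+\gamma$. Then $\alpha,\beta,\gamma$ are part of a coordinate system, and $T_p$ is the Whitney umbrella $\gamma^2=\alpha\beta^2$.

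The local fundamental group of the complement of the umbrella is abelian. Indeed, the equation is weighted homogeneous, and after the plane $\beta=0$ is removed the complement becomes $(\mathbb C^*)^2\times\mathbb C$. Hence, all local meridians are equal.

Take a nearby map $s_1$ with $\beta=\gamma=0\ne\alpha$. It meets the line over $p$ at two points $z_1\ne z_2$, corresponding to the two branches of $T_p$ at $s_1$. The meridians of these branches act by braids supported in disjoint small discs about $z_1$ and $z_2$. The group $F$ is generated by loops each of which misses one of the discs. As the two meridians act on $F'$ in the same way, they act trivially. ∎

### 3.2. The representation $\Phi$

Let $U$ be the variety of pairs $(s,w)$, where $s\in T$, $w$ is a monic polynomial of degree $10$, and $w\cdot(f\circ s)$ has simple roots. The roots of $w$ are called *white*. Put $P=\pi_1(U)$.

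The projection $U\to T^\circ$ is a locally trivial fibration. The group $B$ of its fiber is the braid group of the white roots in the complement of the black ones. It embeds in the braid group of all roots, so it is a normal subgroup of $P$. The rescaling of $z$ defines an action of $\mathbb C^*$ on $U$, and thus a central element $\zeta\in P$. Its braid is the full twist of all roots.

The group $P$ acts on $\tilde A:=\pi_1(\mathbb C\smallsetminus\{\text{roots}\})$, with the base point near $\infty$. Fix a geometric basis $a_1,\dots,a_m,x_1,\dots,x_{10}$ of loops about the black and white roots, and let $c$ be its product. We denote by $\sigma_i\in B$ the half twist
$$x_i\mapsto x_ix_{i+1}x_i^{-1},\qquad x_{i+1}\mapsto x_i .$$
Define the character $\chi$ of $\tilde A$ by $\chi(a_j)=1$, $\chi(x_i)=-1$, and put $\theta=\chi\rho\colon\tilde A\to R^\times$. This homomorphism is $P$-invariant, and $\theta(c)=1$.

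Let $E$ be the left $R$-module generated by symbols $\partial g$, $g\in\tilde A$, subject to
$$\partial(gh)=\partial g+\theta(g)\,\partial h,\qquad \partial(a_j^2)=0 .$$
It is the direct sum of the cyclic modules $R\,\partial a_j$ and the free modules $R\,\partial x_i$. The rule $\beta(\partial g)=\partial\beta(g)$ defines a representation
$$\Phi\colon P\to\operatorname{Aut}_R(E).$$
It preserves the element $d:=\partial c$ and the $R$-linear form $\varepsilon\colon\partial g\mapsto\theta(g)-1$. Note that $\varepsilon(\partial x_i)=-2=1$ and $\varepsilon(d)=0$. The coefficient of $\partial x_{10}$ in $d$ is $-1$, so $Rd$ is free. Put
$$M=\operatorname{Ker}\varepsilon/Rd .$$

Let $\gamma$ be a product of consecutive basic loops, and let $\tau$ be the full twist about $\gamma$. It conjugates these loops by $\gamma$ and fixes the others. If $g$ is one of the former and $\theta(g)$ commutes with $\theta(\gamma)$, then
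$$\tau^j\partial g=\theta(\gamma)^j\,\partial g+(1-\theta(g))\,\partial(\gamma^j). \tag{3.2.1}$$

All these objects are transported along paths in $U$. We are therefore free to compute in any fiber and in any geometric basis.

### 3.3. Degenerations

A *degeneration* is a germ $t\mapsto(s_t,w_t)$, meromorphic at $t=0$, with values in $U$ for $t\ne0$. A small circle about $t=0$ defines a conjugacy class in $P$. We fix finitely many degenerations with the following braids, where $\sigma$ stands for a half twist and $\tau$ for a full twist.

- **(N1)** $\sigma^3$ for two white roots.
- **(N2)** $\tau^2$ for each of the following sets: three white roots; all roots but one white; all roots but three white.
- **(N3)** For each component of $D$, take two black roots that merge at a tangency with it. We use $\sigma^3$ for these two roots, $\tau^2$ for both of them together with a white root, and $\tau^3$ for one of them together with a white root.
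- **(N4)** For each $i$, $\tau^2$ for the three black roots that merge when $s$ passes through the node $q_i$, simply tangent to the branch of $\nu_i$ and transversal to the other one.

These degenerations exist. White roots can be moved freely, and all black roots are multiplied by $t$ in the family $t^ks(z/t)$. In (N3) and (N4), take a map $s_0$ with the prescribed behavior at $z=0$ and a generic constant vector $v$. In the family $s_0+t^2v$, the merging roots have the form $\lambda_jt+O(t^2)$ with distinct $\lambda_j$, which gives a full twist. At a tangency, $s_0+tv$ gives the half twist. Powers are obtained by a base change.

Let $N\subset P$ be the normal closure of these classes, and put $G=P/N$.

**Lemma 3.3.1.** *One has $N\subset\operatorname{Ker}\Phi$.*

*Proof.* A braid lies in $\operatorname{Ker}\Phi$ if it preserves the homomorphism $\Theta=(\partial,\theta)\colon\tilde A\to E\rtimes R^\times$. The square of each basic loop lies in $\operatorname{Ker}\Theta$. Besides, $\theta(\gamma)=1$ implies $\Theta(\gamma)^3=1$, and $\theta(\gamma)=-1$ implies $\Theta(\gamma)^2=1$.

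Hence, two consecutive basic loops with the same value of $\theta$ have images satisfying the braid relation, and these images are preserved by $\sigma^3$. The twists $\tau^2$ in (N2) and (N3) are about loops $\gamma$ with $\theta(\gamma)=-1$. For $\tau^3$, we have $\gamma=ax$ and $\Theta(\gamma)^6=1$, so $\Theta(\gamma)^3$ is central in the dihedral group generated by $\Theta(a)$ and $\Theta(x)$.

In (N4), write $\gamma=ba'a$ with $\theta(b)=\nu_i'$ and $\theta(a)=\theta(a')=\nu_i$. Then $\theta(\gamma^2)=1$ and $\partial(\gamma^2)=(1+\nu_i')\partial\gamma$. The factor $1+\nu_i'$ annihilates $\partial b$. It also annihilates $\partial a=\frac12(1-\nu_i)\partial a$ and, similarly, $\partial a'$. So $\Theta(\gamma^2)=1$. ∎

**Lemma 3.3.2.** *The loop of any degeneration has finite order under $\Phi$.*

*Proof.* After a base change, the family of lines $\mathbb P^1$ has a semistable model in which the roots and $\infty$ are disjoint sections and $s_t$ extends to a morphism to $\mathbb P^2$. The braid is then a product of powers of commuting twists, about $c$ and about the vanishing circles $\gamma$.

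Each $\gamma$ is mapped to a small ball in $\mathbb P^2$. The local group of a simple singularity modulo the squares of the meridians is finite, since the double covering is a quotient singularity. Hence $\theta(\gamma)^j=1$ for some $j>0$, and $\Theta(\gamma)^{3j}=1$. The $3j$-th power of the twist about $\gamma$ changes any loop by inserting conjugates of $\gamma^{\pm3j}$, so it preserves $\Theta$. The same applies to $c$. ∎

## 4. Proof of Theorem 1.2.1

We do not compute all of $G$. Instead, we single out a normal subgroup $H$, bound it from above in Sections 4.2 and 4.3, and use $\Phi$ to show that the bound is sharp and that $H$ has a complement.

### 4.1. The subgroup $H$

Let $A=\tilde A/\langle\!\langle c\rangle\!\rangle=\pi_1(\mathbb P^1\smallsetminus\{\text{roots}\},\infty)$ and $K=\operatorname{Ker}(A\to F)$. Identify $F$ with $\langle a_1,\dots,a_{m-1}\rangle\subset A$, and write $k^g=gkg^{-1}$ for $k\in K$, $g\in A$. Then $K$ is freely generated by the elements $x_i^g$, $g\in F$.

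Pushing the point $\infty$ embeds $A$ in the mapping class group of the marked sphere, and $A\cap B=K$, see [Bi]. Thus, we regard $K$ as a normal subgroup of $P$. One has $\beta k\beta^{-1}=\beta(k)$ for $\beta\in P$, and $K$ acts on $A$ by conjugation. As a braid, $x_i$ moves the $i$-th white root once around $\infty$.

For $j=2$ or $10$, let $A_j\subset A$ be the group of the complement of a disc containing the first $j$ white roots:
$$A_j=\langle a_1,\dots,a_m,\ x_1\cdots x_j,\ x_{j+1},\dots,x_{10}\rangle .$$

**Lemma 4.1.1.** *For each $g\in A_j$, there is $\beta\in B$ preserving $A_j$ such that $\beta(x_i)=x_i^g$ for all $i\le j$. Furthermore, for each $g\in A$ there is $\beta\in B$ with $\beta(x_i)=x_i^g$ for all $i\le10$.*

*Proof.* Pushing the disc along a suitable loop, we obtain the first statement for some element of $A_j$ with a prescribed image in $F$. It remains to multiply the braid by an element of $K\cap A_j$. For the second statement, take $j=10$ and multiply by an element of $K$. ∎

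In particular, $K$ is generated by the $B$-orbit of $x_1$. Also, any relation between $x_1,\dots,x_{10}$ that holds in $G$, or modulo its center, holds for $x_1^g,\dots,x_{10}^g$.

Let $K^\circ$ be the kernel of $K\to\mathbb Z$, $x_i^g\mapsto1$, and put $u_i=x_ix_{i+1}^{-1}$. The group $B$ is generated by the $\sigma_i$ and the standard braids $\beta_j$ moving the first white root around the $j$-th black one. The braid $\beta_j$ fixes $x_2,\dots,x_{10}$ and preserves $\langle a_1,\dots,a_m,x_1\rangle$. Thus, each generator of $B$ fixes some $x_i$. Modulo the normal closure of $u_1$ in $B$, all $x_i$ are equal, so their class is $B$-invariant and generates $K$. It follows that
$$K^\circ\text{ is generated by the }B\text{-orbit of }u_1. \tag{4.1.2}$$

Denote by $H$ the image of $K^\circ$ in $G$. It is a normal subgroup, and $H\subset[G,G]$ because $u_1=[\sigma_1,x_2]$.

**Lemma 4.1.3.** *In $G$, the elements $x_i^2$ and $(x_1x_2x_3)^2$ are central, and $u_i^3=1$.*

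*Proof.* Rescaling $z$, we see that the twist of all roots but the last one equals $\zeta x_{10}^{\pm1}$ in $P$. Likewise, the twist of all roots but the last three is the product of three commuting elements: $\zeta$, $(x_8x_9x_{10})^{\pm1}$, and the twist of these three roots. So (N2) gives the first two statements. Being conjugate, all $x_i^2$ are equal.

By (N1), $\sigma_i^3$ fixes $x_i$ and $x_{i+1}$ in $G$, which amounts to the braid relation. Then $(x_ix_{i+1})^3=x_i^6$, that is, $u_i^3=1$. ∎

### 4.2. The commutators

Call an element $k\in K$ *even* if $\chi(k)=1$. In this section, $\equiv$ denotes congruence modulo the center of $G$.

**Lemma 4.2.1.** *For $g\in A_2$, the element $u_1^g$ commutes in $G$ with all even elements of $K\cap A_2$. The same holds for each $u_i$, with the disc taken about the white roots $i$ and $i+1$.*

*Proof.* Let $B'\subset B$ be the group of braids in which the disc and its two roots stay in place. Let $K'$ be the normal closure of $x_3,\dots,x_{10}$ in $A_2$. Applying Section 4.1 to the complement of the disc, we see that $K'\subset B'$ and that $K'$ is generated by the $B'$-orbit of $x_3$.

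Join the disc to $\infty$ by the path used to define $x_1$ and $x_2$. The group $B'$ is generated by $x_3$ and the braids avoiding this path, and the latter fix $u_1$. By Lemma 4.1.3, $x_3u_1x_3^{-1}\equiv u_1^{-1}$ and $x_3^2$ is central. Hence, conjugation by $B'$ preserves the set $\{u_1,\ x_3u_1x_3^{-1}\}\subset G$, and each conjugate of $x_3$ interchanges its elements. So the even elements of $K'$ commute with $u_1$.

Next, $x_1x_2\equiv u_1=u_1^{-2}\equiv[x_3,x_1x_2]$. By Lemma 4.1.1, each $(x_1x_2)^g$, $g\in A_2$, is congruent to an even element of $K'$. These elements and $K'$ generate $K\cap A_2$, which proves the case $g=1$. The general case follows by applying the braid given by Lemma 4.1.1 for $j=2$. ∎

The proof also shows that, modulo the center, each $x_j$ inverts each $u_i$. Hence the $u_i$ commute modulo the center.

**Lemma 4.2.2.** *The subgroup $[H,H]$ is centralized by $B$. In particular, $H$ is nilpotent of class at most $2$ and has exponent $3$.*

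*Proof.* Fix $g\in F$; it is fixed by all $\sigma_i$. By Lemma 4.2.1,
$$[u_i,u_j^g]=1\quad\text{whenever }|i-j|\ne1 .$$
A suitable product of the $\sigma$'s takes $(x_i,\dots,x_{i+3})$ to
$$(x_i,\ x_{i+3},\ x_{i+3}^{-1}x_{i+1}x_{i+3},\ x_{i+3}^{-1}x_{i+2}x_{i+3}).$$
Modulo the center, it takes $u_i$ to $u_iu_{i+1}u_{i+2}$ and $u_{i+2}$ to $u_{i+1}^{-1}$, and likewise for the conjugates by $g$. Apply it to the relations $[u_i,u_{i+2}^g]=[u_{i+2},u_i^g]=1$. We find that $u_iu_{i+2}$ commutes with $u_{i+1}^g$, and that $u_{i+1}$ commutes with $(u_iu_{i+2})^g$. Therefore,
$$[u_1,u_2^g]=[u_3^{-1},u_2^g]=[u_3^{-1},(u_4^g)^{-1}]=[u_5,(u_4^g)^{-1}]=[u_5,u_6^g].$$

The first expression is fixed by $\sigma_i$ for $i\ge4$, and the last one is fixed by $\sigma_i$ for $i\le3$. The braid $\beta_j$ fixes $u_5,u_6$ and takes $g$ to $kg$, where $k$ is an even element of $K\cap\langle a_1,\dots,a_m,x_1\rangle$. By Lemma 4.2.1, $k$ commutes with $u_6^g$, so $\beta_j$ fixes the last expression too. Thus, $[u_1,u_2^g]$ is centralized by $B$.

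Up to central factors, $H$ is generated by the elements $u_1^g$, $u_2^g$, $g\in F$, and the even elements of $K'$. Hence $u_1$ is central in $H$ modulo the subgroup centralized by $B$, and the first statement follows from (4.1.2). Finally, a group of class at most $2$ generated by elements of order $3$ has exponent $3$. ∎

### 4.3. The abelianization

We keep the notation $u_i$ for $\partial u_i=\partial x_i-\partial x_{i+1}$.

**Lemma 4.3.1.** *The map $\partial$ induces a $P$-equivariant isomorphism $H/[H,H]\to M$.*

*Proof.* An element $h\in K^\circ$ acts on $A$ by conjugation. Hence it acts on $E/Rd$ by
$$e\mapsto e-\varepsilon(e)\,\partial h. \tag{4.3.2}$$
By Lemma 3.3.1, $\partial$ descends to a homomorphism $H\to M$. We show in four steps that the relations of $M$ already hold in $H/[H,H]$.

*Step 1: the universal module.* Repeat the definition of $E$ for the group $A$, the ring $\mathbb FF$, and the product of $\chi$ with the projection $A\to F$, omitting the relations $\partial(a_j^2)=0$. The result is the free $\mathbb FF$-module $E_F$ on $\partial a_1,\dots,\partial a_{m-1},\partial x_1,\dots,\partial x_{10}$. The group $P$ acts on it semilinearly, and $B$ acts linearly. Let $M_F\subset E_F$ be the kernel of $\varepsilon$, so that $E_F=M_F\oplus\mathbb FF\,\partial x_1$.

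The elements $a_j-1$, $j<m$, form a free basis of the augmentation ideal of $\mathbb FF$. Hence, forgetting the $\partial a_j$ identifies $M_F$ with the space of sums $\sum r_i\,\partial x_i$ of total augmentation zero. This projection takes $\partial(x_i^g)$ to $g\,\partial x_i$ for $g\in F$. So the elements $\partial(x_i^gx_1^{-1})$, $(i,g)\ne(1,1)$, form an $\mathbb F$-basis of $M_F$.

On the other hand, all $(x_i^g)^2$ are equal and central in $G$, so the elements $x_i^gx_1^{-1}$ generate $H$. In view of Lemma 4.2.2, the map $K^\circ\to H/[H,H]$ factors through $\partial$, and $H/[H,H]=M_F/W$ for a $P$-invariant subspace $W$. It contains $(\beta-1)M_F$ for all $\beta\in N$. We must prove that it contains the kernel of the epimorphism $M_F\to M$.

By (4.1.2), the $B$-orbit of $u_1$ spans $M_F$. Hence, if $u$ lies in this orbit and a $B$-invariant subspace contains $\lambda u$, $\lambda\in\mathbb FF$, then it contains $\lambda M_F$. This remark applies to the quotients of $M_F$ below as well.

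*Step 2: reduction to $\Pi$.* Let $\beta$ be one of the first two loops in (N3). It acts on $F$ as $\sigma^3$ or $\sigma^4$, where $\sigma$ is a tangency meridian. It fixes an element $u$ of the orbit, formed by two white roots not involved in the degeneration. For $g\in F$, we have $(\beta(g)-g)u=\beta(gu)-gu\in W$, whence $(\beta(g)-g)M_F\subset W$. The same holds for the conjugates of $\beta$.

The right ideal generated by all these differences is two-sided, since
$$g_1(\beta(g_2)-g_2)=(\beta(g_1g_2)-g_1g_2)-(\beta(g_1)-g_1)\beta(g_2).$$
Both $\sigma^3$ and $\sigma^4$, and hence $\sigma$, act trivially on the quotient ring. By Lemma 3.1.1, this ring is $\mathbb F\Pi$.

We can thus replace $E_F$ and $M_F$ with $E_\Pi=\mathbb F\Pi\otimes_{\mathbb FF}E_F$ and $M_\Pi=\mathbb F\Pi\otimes_{\mathbb FF}M_F$, on which $P$ acts linearly. The sum $W_0=\sum_{\beta\in N}(\beta-1)M_\Pi$ is a $P$-invariant $\mathbb F\Pi$-submodule contained in the image of $W$. Write $\sim$ for congruence modulo $W_0$. If $\beta\in N$ fixes some $\partial x_i$, then $\beta e\sim e$ for all $e\in E_\Pi$.

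*Step 3: the squares of meridians.* Near a tangency, take consecutive basic loops $b,a,x,x'$, where $b,a$ surround the merging black roots and $x,x'$ are white. Let $\mu=\theta(a)=\theta(b)$ and
$$v=2\,\partial a+(\mu-1)\,\partial x .$$
By (3.2.1), the twists about $ax$ and $bax$ satisfy, respectively,
$$\tau^3\partial x-\partial x=(1-\mu+\mu^2)v=(1+\mu)^2v,\qquad \tau^2v=\mu^4v .$$
The greatest common divisor of $(1+\mu)^2$ and $\mu^4-1$ in $\mathbb F[\mu]$ is $1+\mu$. So (N3) gives
$$0\sim(1+\mu)v=2\,\partial(a^2)+(\mu^2-1)\,\partial x .$$
Applying the half twist that takes $x$ to $x'$ and subtracting, we get $(\mu^2-1)(\partial x-\partial x')\sim0$. Hence $\mu^2-1$ annihilates $M_\Pi/W_0$.

We can therefore impose on $E_\Pi$ the relations $\mu^2=1$ for all meridians, and then the relation $\partial(a^2)=0$. The monodromy is transitive on the black roots belonging to one component of $D$, the corresponding incidence variety being irreducible. So we can impose all relations $\partial(a_j^2)=0$.

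*Step 4: the nodes.* Near a degeneration (N4), take consecutive basic loops $b,a',a,x,x'$, the first three as in the proof of Lemma 3.3.1. Put $q=(1-\nu_i)(1+\nu_i')$, so that $q\nu_i=-q$, $q\nu_i'=q$, and $q\,\partial b=0$. By (3.2.1), for $\gamma=ba'a$ we have
$$0\sim\tau^2\partial a-\partial a=q\,\partial\gamma=q(\partial a'-\partial a).$$
The twist about $ax$ fixes $\partial a'$ and takes $q\,\partial a$ to $q\,\partial a+2q(\partial a-\partial x)=q\,\partial x$. Hence $q(\partial a'-\partial x)\sim0$. The same holds for $x'$, so $q(\partial x-\partial x')\sim0$, and $q$ annihilates $M_\Pi/W_0$.

We have obtained all defining relations of $R$ and $E$, and the lemma follows. ∎

### 4.4. The splitting

Put $Z=[H,H]$. Tensor and exterior products below are over $\mathbb F$, and the subscript $B$ denotes coinvariants. By Lemmas 4.2.2 and 4.3.1, the commutator induces an epimorphism $(\Lambda^2M)_B\to Z$.

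**Lemma 4.4.1.** *This epimorphism is an isomorphism, $\Phi$ is injective on $H$, and $Z$ is central in $G$.*

*Proof.* By (4.3.2), an element $h\in H$ acts on $\operatorname{Ker}\varepsilon$ by $e\mapsto e+\langle e,\partial h\rangle d$. This defines a biadditive $P$-invariant pairing $M\times M\to R$, which we compute.

Let $\ell_i(e)$ be the sum of the coefficients of $\partial x_i$ and $\partial x_{i+1}$ in $e$, and let $\lambda(e)$ be the coefficient of $\partial x_{10}$. Directly from the definitions,
$$\sigma_ie=e+\ell_i(e)u_i,\qquad \zeta e=e-\varepsilon(e)d .$$
By (3.2.1), the twist about $cx_{10}^{-1}$ acts on $\operatorname{Ker}\varepsilon$ as the involution $e\mapsto-e+\lambda(e)d$. Hence, so does $x_{10}$. Then $x_9=\sigma_9x_{10}\sigma_9^{-1}$ acts as $e\mapsto-e+(\lambda(e)+\ell_9(e))d$. It follows that $\langle e,u_9\rangle=-\ell_9(e)$ and, by conjugation, $\langle e,u_1\rangle=-\ell_1(e)$.

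Since the orbit of $u_1$ spans $M$, each class in $(M\otimes M)_B$ has the form $e\otimes u_1$. Comparing $\sigma_1^{-1}e\otimes u_2$ with its image $e\otimes(u_2+u_1)$ under $\sigma_1$, we see that this class equals $-\ell_1(e)u_1\otimes u_2$. So it vanishes if $\langle e,u_1\rangle=0$. Thus, the pairing embeds $(M\otimes M)_B$ in $R$. As $2$ is invertible, the map
$$\omega\colon(\Lambda^2M)_B\to R,\qquad e\wedge e'\mapsto\langle e,e'\rangle-\langle e',e\rangle,$$
is also injective.

By (4.3.2), the commutator of $h,h'\in H$ acts on $E$ by
$$e\mapsto e+\varepsilon(e)\,\omega(\partial h\wedge\partial h')\,d. \tag{4.4.2}$$
Hence $(\Lambda^2M)_B\cong Z$, and $\Phi$ is injective on $Z$. By Lemma 4.3.1, it is injective on $H$. The maps (4.4.2) commute with $\Phi(G)$, and $H$ is normal, so $Z$ is central. ∎

**Proposition 4.4.3.** *One has $G=H\rtimes Q_0$, where $Q_0$ contains the kernel of $\Phi$ on $G$. The group $H$ has $Q_0$-equivariant endomorphisms with $\varphi\psi=\mathrm{id}\ne\psi\varphi$.*

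*Proof.* In $G$ we have $x_1^2=\zeta^{\pm2}$, and $\Phi(\zeta)^3=1$. So $j=\Phi(x_1)^3$ is an involution. It acts as $-1$ on $M$ and trivially on $Rd$ and $E/\operatorname{Ker}\varepsilon$. Identify $H$ with $\Phi(H)$, and let $G_1\subset G$ be the preimage of the centralizer of $j$. Then $H\cap G_1=Z$.

Any conjugate of $j$ under $G$ has the form $hj$ with $h\in H$. Being an involution, it equals $h^2jh^{-2}$. Hence $G=HG_1$.

The submodule of $E$ fixed by $j$ is an extension of $R$ by $Rd$. An element $g\in G_1$ acts on it by $e\mapsto e+\varepsilon(e)\eta(g)d$, and $\eta\colon G_1\to R$ is a homomorphism. By (4.4.2), it restricts to $\omega$ on $Z$. Composing $\eta$ with an $\mathbb F$-linear left inverse of $\omega$, we obtain a retraction $G_1\to Z$. Its kernel $Q_0$ is a complement to $H$ and contains $\operatorname{Ker}\Phi$.

Each $e\in M$ has a unique lift to $H$ inverted by $j$. These lifts identify $H$ with $M\times(\Lambda^2M)_B$, with the product
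$$(e,z)(e',z')=(e+e',\ z+z'+\tfrac12\,e\wedge e').$$
The group $Q_0$ commutes with $j$, so it acts through the first factor. This action is $R$-linear, as is that of $B$ on $M$. Hence each $y\in R$ defines a $Q_0$-equivariant endomorphism
$$\varphi_y\colon(e,z)\mapsto(ye,\ (\Lambda^2y)z),$$
and $\varphi_y\varphi_{y'}=\varphi_{yy'}$. The module $M$ is faithful, as $Ru_1$ is free. It remains to take $\varphi=\varphi_y$ and $\psi=\varphi_{y'}$ with $y,y'$ as in Lemma 2.3.1. ∎

### 4.5. The compactification

Choose a smooth projective compactification $\bar U\supset U$ whose boundary $\bigcup\Delta_i$ has simple normal crossings. After further toroidal blow-ups, each of the degenerations (N1)–(N4) meets the boundary at a smooth point. Its loop is then a power of a meridian $\delta_i$ of some $\Delta_i$.

By Lemma 3.3.2, $\Phi(\delta_i)$ has finite order $m_i$. Put
$$\Gamma=P/\langle\!\langle\delta_i^{m_i}\rangle\!\rangle .$$
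The normal subgroup factored out lies in $\operatorname{Ker}\Phi$, and it contains $N$ by Lemma 3.3.1. Hence $\Gamma=H\rtimes Q$ for a quotient $Q$ of $Q_0$, and $\varphi,\psi$ are $Q$-equivariant.

The group $\Gamma$ is the fundamental group of the orbifold (root stack) $\mathcal U$ obtained by giving $\Delta_i$ the multiplicity $m_i$. Let $\mathcal L_i=\mathcal O(\Delta_i/m_i)$, and let $\mathcal X$ be the projectivization of $(\mathcal O\oplus\bigoplus_i\mathcal L_i)^{\oplus3}$ over $\mathcal U$. Then $\pi_1(\mathcal X)=\Gamma$.

A nontrivial isotropy element of $\mathcal U$ acts on the fiber of this vector bundle with at least two eigenvalues, each of multiplicity at least $3$. So the complement of the locus $X^\circ\subset\mathcal X$ with trivial isotropy has codimension at least $3$, and $\pi_1(X^\circ)=\Gamma$. The coarse space $X$ of $\mathcal X$ is normal. It is projective, since raising the fiber coordinates to the power $\prod m_i$ maps it finitely to a projective bundle over $\bar U$. This proves Theorem 1.2.1. ∎

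## 5. Cuspidal curves

In Sections 5.1–5.3, $(X,X^\circ)$ is an arbitrary good pair, $\Gamma=\pi_1(X^\circ)$, and the notation is independent of §§2–4. We ignore subsets of codimension at least $2$ whenever only the fundamental group is concerned.

We use the following case of Nori's lemma [No, Lemma 1.5]. Let $Y'\to Y$ be a surjective morphism of smooth connected varieties, with reduced fibers and connected general fiber $Y'_b$. Then the sequence $\pi_1(Y'_b)\to\pi_1(Y')\to\pi_1(Y)\to1$ is exact.

### 5.1. The discriminant

Let $\mathcal L$ be a sufficiently high power of an ample line bundle on $X$, and put $\mathcal V=H^0(X,\mathcal L)^{\oplus\dim X}$. A generic $s\in\mathcal V$ has $n\gg0$ simple zeros, all in $X^\circ$. Let $\Sigma=\{\delta=0\}$ be the closure of the set of sections with a multiple zero in $X^\circ$. It is an irreducible conical hypersurface.

Jets of small order at several points are independent. So a zero outside $X^\circ$ occurs in codimension at least $3$, a zero of corank at least $2$ in codimension $4$, and a curvilinear zero of length $j$ in codimension $j-1$. Thus, in codimension $2$ we only have two double zeros or one curvilinear triple zero. The family is versal there, and $\Sigma$ has a transversal node or cusp, respectively.

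Let $Y$ be the blow-up of $X^\circ\times X^\circ$ along the diagonal, so that $\pi_1(Y)=\Gamma^2$. A point $b\in Y$ defines a subscheme of length $2$. The subspaces $\mathcal V_b\subset\mathcal V$ of sections vanishing on these subschemes form a vector bundle $\mathcal W\to Y$.

If $b$ lies on the exceptional divisor, then $\mathcal V_b\subset\Sigma$, and a generic point of $\mathcal V_b$ is smooth in $\Sigma$. The same count shows that only two degenerations occur in codimension $1$ in $\mathcal V_b$:

- **(a)** a second double zero appears;
- **(b)** the scheme $b$ extends to a curvilinear triple zero.

### 5.2. The monodromy

Let $\mu$ be a meridian of $\Sigma$, and let $\tilde\Gamma$ be the quotient of $\pi_1(\mathcal V\smallsetminus\Sigma)$ obtained by making $\mu^2$ central. Following the zeros along a loop, we get a homomorphism
$$\mathfrak m\colon\tilde\Gamma\to\Gamma^n\rtimes\mathbb S_n .$$
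With a suitable choice of paths to the zeros, it takes $\mu$ to the transposition $(12)$.

**Lemma 5.2.1.** *The image of $\mathfrak m$ is $W_n(\Gamma)$, and its kernel is central.*

*Proof.* Over $\mathcal V\smallsetminus\Sigma$, the projection $\mathcal W\to\mathcal V$ is the connected covering of ordered pairs of distinct zeros. Let $\Sigma'\subset\mathcal W$ be the closure of the locus where the two marked zeros are distinct and some third zero is multiple. Along the other divisors over $\Sigma$, the projection is ramified with index $2$. Hence the stabilizer of two zeros in $\tilde\Gamma/\langle\mu^2\rangle$ is a quotient of $\pi_1(\mathcal W\smallsetminus\Sigma')$, compatibly with the maps to $\Gamma^2$.

The hypersurface $\Sigma'$ contains no fiber $\mathcal V_b$. By Nori's lemma, for generic $b$ we have an exact sequence
$$\pi_1(\mathcal V_b\smallsetminus\Sigma')\to\pi_1(\mathcal W\smallsetminus\Sigma')\to\Gamma^2\to1. \tag{5.2.2}$$
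So the image of $\mathfrak m$ is doubly transitive, and the stabilizer of two zeros maps onto $\Gamma^2$. The image therefore contains all conjugates of $(12)$. It is generated by such conjugates, so it equals $W_n(\Gamma)$.

We claim that (5.2.2) is also exact for $b$ on the exceptional divisor. The hypersurface $\Sigma'$ does not pass through a generic point of type (b), since a triple zero cannot split into two zeros and a further double one. At a generic point of type (a), it is smooth and transversal to $\mathcal V_b$. So the cone $\Sigma'\cap\mathcal V_b$ is reduced, and a generic line in $\mathcal V_b$ meets it transversally in as many points as its degree. This line can be moved to a generic line in a nearby generic fiber without changing the topology of the punctured line. By Zariski's theorem [Z1], its group maps onto the group of that fiber, and the claim follows.

Thus, modulo $\mu^2$, each element of $\operatorname{Ker}\mathfrak m$ comes from a loop in a fixed special fiber $\mathcal V_b$, and this loop can be chosen in the smooth part of $\Sigma$. Pushed off the exceptional divisor, it projects to a loop in a punctured tubular neighborhood of the smooth part of $\Sigma$. All such loops commute with the meridian. So the normal subgroup $\operatorname{Ker}\mathfrak m$ commutes with one meridian, hence with all of them. The meridians generate $\tilde\Gamma$. ∎

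### 5.3. Proof of Theorem 1.2.2

Fix $b$ on the exceptional divisor and a splitting $\mathcal V=\mathcal V_b\oplus\mathcal V'$. Since $\delta$ vanishes on $\mathcal V_b$, the formula
$$\tilde\delta(t,v,v')=t^{-2}\delta(v+t^2v')$$
defines a polynomial on $\mathbb C\times\mathcal V_b\times\mathcal V'$. Its restriction to $t=0$ is $d\delta_v(v')\not\equiv0$.

Away from $t=0$, the hypersurface $\tilde\Sigma=\{\tilde\delta=0\}$ is identified with $\mathbb C^*\times\Sigma\subset\mathbb C^*\times\mathcal V$. So it is irreducible. A meridian of $\{t=0\}$ is the product of the generator of $\pi_1(\mathbb C^*)$ and $\mu^2$. Killing it amounts to making $\mu^2$ central. Hence, the complement of $\tilde\Sigma$ has fundamental group $\tilde\Gamma$.

We check that, in codimension $2$, the singularities of $\tilde\Sigma$ are still nodes and cusps. New singular points can only occur where $t=0$ and $d\delta_v=0$. It suffices to consider a generic $v$ of type (a) or (b) and a generic $v'$.

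In case (a), locally $\delta=\delta_1\delta_2$, where $\delta_1$ vanishes on $\mathcal V_b$ and $\delta_2$ has nonzero differential along $\mathcal V_b$. The function $t^{-2}\delta_1(v+t^2v')$ is a unit, so $\tilde\Sigma$ is smooth.

In case (b), consider the versal family $z^3+pz+q$. Up to a unit, $\delta=4p^3+27q^2$. On $\mathcal V_b$, the cubic has the form $(z-\epsilon)^2(z+2\epsilon)$, where $\epsilon$ is a local coordinate function. After the substitution, $p=-3\epsilon^2+t^2p_1$ and $q=2\epsilon^3+t^2q_1$, where $q_1$ is a unit since $v'$ is generic. Hence, up to a unit,
$$\tilde\delta=108(q_1+\epsilon p_1)\,\epsilon^3+(27q_1^2-36\epsilon^2p_1^2+4t^2p_1^3)\,t^2 .$$
This is a transversal cusp.

The polynomial $\tilde\delta$ is weighted homogeneous, with weights $1,3,1$ for $t,v,v'$. Replace each coordinate of $v$ with the sum of the cubes of three new variables. The corresponding map of affine spaces is flat, has reduced irreducible fibers, and is smooth outside codimension $3$. Its general fiber is a product of affine Fermat cubic surfaces, which are simply connected. So we obtain an irreducible homogeneous polynomial with the same singularities in codimension $2$. By Nori's lemma, the group of its complement is again $\tilde\Gamma$.

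Passing to the projective hypersurface factors out the class of the scalar circle. This loop only rescales the section $v+t^2v'$, so it lies in $\operatorname{Ker}\mathfrak m$. A generic plane section of the projective hypersurface is an irreducible cuspidal curve, and its complement has the same group by [Z1]. By Lemma 5.2.1, this group is a central extension of $W_n(\Gamma)$. ∎

### 5.4. Proof of Theorem 1.1.1

Apply Theorem 1.2.2 to the pair given by Theorem 1.2.1. We obtain an irreducible cuspidal curve $C$ and a central extension
$$1\to Z_0\to\pi\to W\to1,\qquad \pi=\pi_1(\mathbb P^2\smallsetminus C),\quad W=W_n(\Gamma).$$

By [BHMS, Theorem A], a subgroup of a finite product of finitely presented groups is finitely presented if it surjects onto each pair of factors. This applies to the finite index subgroup $W\cap\Gamma^n$ of $W$. So $W$ is finitely presented, and the abelian groups $Z_0$ and $H^2(W;Z_0)$ are finitely generated.

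Extend $\varphi$ and $\psi$ to $\Gamma$ by the identity on $Q$, and let them act on $W$ coordinatewise. Since $H\subset[\Gamma,\Gamma]$, we have $H^n\subset W$. The relation $\varphi\psi=\mathrm{id}$ persists, and $\operatorname{Ker}\varphi$ is a nontrivial subgroup of $H^n$.

On $H^2(W;Z_0)$ we have $\psi^*\varphi^*=\mathrm{id}$. As this group is finitely generated, $\varphi^*$ and $\psi^*$ are mutually inverse automorphisms. The group $H^n$ is locally finite, so $W\to W/H^n$ is an isomorphism on rational homology. Since $\varphi$ induces the identity on $W/H^n$, the automorphism $\varphi^*$ is the identity modulo torsion. Hence it has finite order, say $j$.

Both $\varphi^j$ and $\psi^j$ fix the class of the extension, so they lift to endomorphisms of $\pi$ identical on $Z_0$. The composition of the lifts induces the identity on $Z_0$ and $W$, so it is an automorphism. Therefore, the lift of $\varphi^j$ is a split epimorphism $\pi\to\pi$. Its kernel $L$ is isomorphic to $\operatorname{Ker}\varphi^j\subset H^n$, which is a nontrivial nilpotent group of exponent $3$. ∎

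### 5.5. Concluding remarks

The degree of the curve $C$ is very large, and we have not estimated it. By [YZ], a curve with a non-Hopfian group has degree at least $6$; we do not know the minimal value. Nor do we know whether a union of lines can have a non-Hopfian group.
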